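\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\kk{\Bbbk}
\def\Aff{\mathbb{A}}
\def\Gm{\mathbb{G}_m}
\def\A{\mathcal{A}}
\def\G{\mathcal{G}}
\def\K{\mathcal{K}}
\def\U{\mathcal{U}}
\def\X{\mathcal{X}}
\def\sA{\mathsf{A}}
\def\sB{\mathsf{B}}
\def\one{\mathbf{1}}
\def\Br{\operatorname{Br}}
\def\Hom{\operatorname{Hom}}
\def\wri{\operatorname{wr}}
\def\fin{\mathrm{end}}
\def\co{\colon\thinspace}
\def\tw#1{\langle #1\rangle}

\begin{document}

\title{Legendrian contact homology detects exotic slice disks}
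\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the augmentation of Legendrian contact homology induced by a decomposable Lagrangian disk depends only on the smooth isotopy class of the disk. It is not an invariant of topological isotopy, and so the Chekanov--Eliashberg algebra distinguishes exotic slice disks. The proof combines torus localization on augmentation varieties with Khovanov--Rozansky homology.
\end{abstract}

\maketitle

\section{Introduction}

Legendrian contact homology assigns to a Legendrian knot in standard contact $\R^3$ a differential graded algebra that can be read off from a diagram by counting immersed polygons \cite{Ch}. It is the first layer of relative Symplectic Field Theory \cite{EGH}; further layers have been constructed by Ng \cite{NgSFT} and Duki\'c \cite{Du}. These theories were designed to see the difference between Legendrian and smooth isotopy, but it has long been hoped that they also have something to say about smooth topology itself.

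One route, discussed in \cite{NgSFT}, is to look for a version of the theory that survives stabilization. The same paper shows that rational Symplectic Field Theory does not. A second route begins with augmentations, the one-dimensional representations of the algebra. By work of Rutherford \cite{Ru} and Henry--Rutherford \cite{HR}, the number of augmentations over a finite field is essentially a coefficient of the HOMFLY-PT polynomial. For special families of links, closely related varieties compute part of Khovanov--Rozansky homology \cite{STZ,GL}. In this paper we follow the second route one dimension up, to surfaces in the four-ball.

An exact Lagrangian filling $L$ of a Legendrian knot induces an augmentation $\epsilon_L$ with values in $\Z/2$, whose homotopy class is invariant under exact Lagrangian isotopy. When $L$ is decomposable, that is, built from Legendrian isotopies, minima, and saddles, $\epsilon_L$ can be computed combinatorially \cite{EHK}. This invariant is best known for separating fillings that are smoothly isotopic, such as the five genus-one fillings of the trefoil. Where Lagrangian disks have been shown to be smoothly distinct, as in \cite{LT}, the obstruction has come from elsewhere. Our main result is that for disks, the augmentation is itself a smooth invariant.

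\begin{theorem}[see Theorem~\ref{thm:invariance}]
\label{thm:main1}
If two decomposable Lagrangian disks filling a Legendrian knot are smoothly isotopic rel boundary, then they induce homotopic augmentations.
\end{theorem}

The word ``smoothly'' cannot be replaced by ``topologically''.

\begin{theorem}[see Appendix~B]
\label{thm:main2}
Suppose that a Legendrian knot bounds $k$ decomposable disks with pairwise nonhomotopic augmentations. Then its positive untwisted Whitehead double has a Legendrian representative bounding $k$ decomposable disks that are topologically isotopic rel boundary and have pairwise nonhomotopic augmentations. No two of these disks are smoothly isotopic rel boundary. Arbitrarily large $k$ occur.
\end{theorem}

Thus a count of polygons in a Legendrian diagram can detect an exotic pair of surfaces. As far as we know, the contact homology of knots in $\R^3$ was not previously known to obstruct smooth isotopy of surfaces at all. Exotic surfaces in $B^4$ have been detected by knot Floer homology \cite{JMZ}, by adjunction inequalities \cite{Hay}, and by Khovanov homology \cite{HS}. Whitehead doubling as a source of exotic disks is due to Guth, Hayden, Kang, and Park \cite{GHKP}, who prove an analogue of Theorem~\ref{thm:main2} for smooth disks distinguished by knot Floer homology.

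The proof of Theorem~\ref{thm:main1} has three steps. The augmentations of a Legendrian link form a variety on which a torus acts, with one factor for each component. The first step shows that smooth disks bounded by the components produce an equivariant cohomology class on this variety, whose degree is bounded in terms of the number of positive intersections between the disks. For this we compare the variety with the Rouquier complex of a braid, and then use the filtered cobordism maps of Lobb \cite{Lo} and Wu \cite{Wu}, in the manner of Rasmussen \cite{Ra1}. The comparison is modeled on the special cases in \cite{STZ,GL}. We need it for arbitrary fronts, and so we include a complete proof.

The second step attaches to a decomposable disk $L$ a test link, made of meridians of its saddles, which is slice in the complement of $L$. The idea of recognizing a disk by the curves that are slice in its complement appears in \cite{Hay}. Here the test link has the following effect: a class that is not concentrated at $\epsilon_L$ must be divisible by an extra equivariant parameter.

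In the third step we take two smoothly isotopic disks and form a link from both test links and $k$ parallel copies of the knot. The number of positive intersections does not depend on $k$. If the two augmentations differed, each of the $k$ copies would contribute an extra parameter, and this is impossible when $k$ is large.

Two limitations should be stated. We do not know whether Theorem~\ref{thm:main1} holds for exact Lagrangian disks that are not decomposable. Also, our methods say nothing about stabilized knots, which have no augmentations.

Section~\ref{sec:aug} sets up augmentation varieties and states the main result precisely. The comparison with braids is carried out in Section~\ref{sec:braid}, and the rest of the proof of Theorem~\ref{thm:main1} in Section~\ref{sec:invariance}. Appendix~A contains a computation needed in Section~\ref{sec:braid}, and Appendix~B proves Theorem~\ref{thm:main2}.

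\section{The Augmentation of a Lagrangian Disk}
\label{sec:aug}

In this section we introduce augmentation varieties and the part of their cohomology that we will use. We then describe them in terms of fronts, and recall how a decomposable disk determines an augmentation.

Throughout the paper, $\kk$ is the algebraic closure of $\Z/2$. Varieties are reduced, taken over $\kk$, and defined over $\Z/2$. Legendrian links are oriented, every component has rotation number zero, and every component carries one base point unless we say otherwise.

\subsection{Algebraic setup: augmentation varieties}
\label{ssec:var}

Let $\Lambda$ be a Legendrian link with $c$ components. Let $(\A,\partial)$ be its Chekanov--Eliashberg algebra over $(\Z/2)[t_1^{\pm1},\dots,t_c^{\pm1}]$, graded mod $2$ so that positive crossings are even. For a knot, this is the bottom filtration quotient of the LSFT algebra of \cite{NgSFT}, reduced mod $2$ and with $t$ made central.

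\begin{definition}
An \textit{augmentation} is a ring map $\epsilon\co\A\to\kk$ that vanishes on odd generators and satisfies $\epsilon\circ\partial=0$. The augmentations form an affine variety $X(\Lambda)$. Two augmentations $\epsilon,\epsilon'$ are \textit{homotopic} if $\epsilon-\epsilon'=K\circ\partial$ for some odd $(\epsilon,\epsilon')$-derivation $K\co\A\to\kk$.
\end{definition}

Homotopy is an equivalence relation; see for instance \cite{NRSSZ}. The equation for $K$ is linear, so $\Z/2$-valued augmentations that are homotopic over $\kk$ are homotopic over $\Z/2$.

The torus $T=\Gm^c$ acts on $X(\Lambda)$, multiplying the value of a Reeb chord from component $i$ to component $j$ by $\lambda_i\lambda_j^{-1}$. A \textit{splitting} of $\Lambda$ is a decomposition $\Lambda=\Lambda_1\cup\dots\cup\Lambda_p$ into sublinks, which may link one another. It determines a subtorus $\Gm^p\subset T$ with fixed locus
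\[
X(\Lambda)^{\Gm^p}=X(\Lambda_1)\times\dots\times X(\Lambda_p).
\]
When $p=2$ we only use the copy of $\Gm$ that scales $\Lambda_1$.

A \textit{stable isomorphism} between varieties $Y,Y'$ with a torus action is an equivariant isomorphism $Y\times E\cong Y'\times E'$, where $E,E'$ are linear representations. A Legendrian isotopy induces a stable tame isomorphism of algebras \cite{Ch}. It respects the weights of $T$ \cite{Mi}, and it reduces to the corresponding map for each $\Lambda_i$ when chords between different sublinks are set to zero. An algebraic stabilization multiplies $X(\Lambda)$ by a point or a line. Hence an isotopy induces a stable isomorphism of augmentation varieties. This matches homotopy classes, and on the fixed locus of a splitting it is the product of the stable isomorphisms for the $\Lambda_i$.

\subsection{Algebraic setup: pure classes}
\label{ssec:pure}

Cohomology has coefficients in $\overline{\Q}_\ell$ for some odd prime $\ell$, and we identify this field with $\C$. If a group $G$ acts on $Y$, write
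\[
H^*_{G,c}(Y)=H^*(BG,R\Gamma_c(Y))
\]
for equivariant cohomology with compact supports. For a torus $T$, the Frobenius weights on $H^j_{T,c}(Y)$ are at most $j$.

\begin{definition}
The space of \textit{pure classes} $P_T(Y)=\bigoplus_jP^j_T(Y)$ is given by letting $P^j_T(Y)$ be the summand of $H^j_{T,c}(Y)$ of weight $j$. We omit $T$ when it is trivial.
\end{definition}

This is a module over the polynomial ring $H^*(BT)$. The long exact sequence, the K\"unneth formula, and the Thom isomorphism give the following properties.
\begin{itemize}
\item[(P1)] If $U\subset Y$ is open and invariant with complement $Z$, then
\[
0\to P_T(U)\to P_T(Y)\to P_T(Z)
\]
is exact. We regard $P_T(U)$ as a subspace of $P_T(Y)$.
\item[(P2)] If $T$ acts trivially on $V$, then $P_T(V\times Y)=P(V)\otimes P_T(Y)$.
\item[(P3)] If $E$ is a representation, then $P_T(Y\times E)\cong P_T(Y)$ with degrees shifted by $2\dim E$. Restriction to $Y\times 0$ is multiplication by the product of the weights of $E$.
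\end{itemize}

Write $H^*(B\Gm)=\C[\alpha]$. A class $\xi\in P_{\Gm}(Y)$ restricts to a polynomial in $P(Y^{\Gm})[\alpha]$. We call the degree of this polynomial the \textit{$\alpha$-degree} of $\xi$, with the convention that the zero polynomial has degree $-\infty$.

\begin{lemma}
\label{lem:degree}
Let $\Gm$ act on $Y$. Suppose that $Y$ is filtered by invariant open subsets, and that each successive difference $W$ is of one of the following kinds:
\begin{enumerate}
\item $W$ carries an invertible function of weight $\pm1$;
\item $W$ is an invariant open subset of $V\times E$, where $\Gm$ acts trivially on $V$, and $E$ is a representation of dimension at least $\nu$ with no zero weights.
\end{enumerate}
Then every nonzero $\xi\in P_{\Gm}(Y)$ has $\alpha$-degree at least $\nu$.
\end{lemma}

\begin{proof}
Let $U$ be the smallest set in the filtration with $\xi\in P_{\Gm}(U)$. By (P1), $\xi$ has nonzero restriction to the last difference $W\subset U$. In case (1) we have $W\cong\Gm\times W'$, so $H^j_{\Gm,c}(W)=H^{j-1}_c(W')$ contains no pure classes. We are therefore in case (2), and $\xi|_W$ has $\alpha$-degree at least $\nu$ by (P1) and (P3). Restriction to fixed loci commutes with extension by zero, and $P(U^{\Gm})\to P(Y^{\Gm})$ is injective. The lemma follows.
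\end{proof}

\subsection{Combinatorial description of the variety}
\label{ssec:comb}

Take the $xy$ projection of $\Lambda$ to be the resolution of a front \cite{NgCLI}, with base points at right cusps. A crossing of the front is \textit{even} if its strands point in the same horizontal direction, and \textit{odd} otherwise. We recall the description of $X(\Lambda)$ by Morse complex sequences \cite{HR,Su}.

Assign a value in $\kk$ to each even crossing and a nonzero value to each $t_i$, and scan the front from left to right. At each vertical line we have a vector space with basis $e_1,e_2,\dots$ indexed by the strands from bottom to top. It is graded mod $2$ by the direction of the strands, and it carries an odd differential $d$ whose entries count half-disks to the left of the line. At a singularity involving strands $k$ and $k+1$, these data change as follows.
\begin{itemize}
\item At a left cusp, add a direct summand with $de_{k+1}=e_k$.
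\item At an even crossing with value $a$, pass to the basis $e_k'=e_{k+1}+ae_k$, $e'_{k+1}=e_k$.
\item At an odd crossing, require $\langle de_{k+1},e_k\rangle=0$ and exchange $e_k$ and $e_{k+1}$.
\item At a right cusp, require $\langle de_{k+1},e_k\rangle=1$, or $t_i^{\pm1}$ if the cusp has a base point, and take the quotient by $e_{k+1}$ and $de_{k+1}$.
\end{itemize}
The augmentations are exactly the assignments that meet all of these requirements.

A \textit{pinch site} is a place where two adjacent strands $k,k+1$ point in opposite directions. It determines a regular function $f=\langle de_{k+1},e_k\rangle$ on $X(\Lambda)$. The \textit{meridian} $\mu$ of the site is a small standard unknot with both cusps just below strand $k$, whose upper arc rises across the two strands and then descends across them. We orient $\mu$ so that this arc points in the same direction as strand $k$. Set
\[
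\mathcal{H}=\{(a,b)\in\Aff^2 : 1+ab\neq0\}.
\]

\begin{lemma}
\label{lem:meridian}
There is an equivariant isomorphism
\[
X(\Lambda\cup\mu)\cong\{(\epsilon,a,b)\in X(\Lambda)\times\mathcal{H} : f(\epsilon)a=0\}
\]
that is the identity on $X(\Lambda)=\{a=b=0\}$. Here $a,b$ are the values of the two crossings of $\mu$ with strand $k$, and have opposite weights.
\end{lemma}

\begin{proof}
The left cusp of $\mu$ creates vectors $g_1,g_2$ with $dg_2=g_1$. The first crossing replaces $e_k$ by $e_k'=e_k+ag_2$. The coefficient of $g_2$ in $de_{k+1}$ is now $fa$, so the second crossing requires $fa=0$. The third crossing imposes no condition. The fourth replaces $g_2$ by $g_2'=g_2+be_k'$, and the right cusp requires that $\langle dg_2',g_1\rangle=1+ab$ be nonzero.

The original complex maps isomorphically to the quotient by $g_2'$ and $dg_2'$, and in this quotient $e_k=(1+ab)e_k'$. So the only effect of $\mu$ on the rest of the front is that of an extra base point on strand $k$ with value $(1+ab)^{\pm1}$. Sliding it along $\Lambda$ to the existing base point rescales the coordinates by powers of $1+ab$.
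\end{proof}

Call a strand $+$ if it points right and $-$ if it points left. A vertical line meets the front in a \textit{sign sequence}, read from bottom to top.

\begin{definition}
A front with $n=r+s$ left cusps is in \textit{standard position} if it has the following form. It begins with $r$ nested left cusps surrounding $s$ stacked left cusps, continues with crossings only, and ends with $n$ stacked right cusps. The sign sequences before and after the crossings are
\[
\kappa_*=(-)^r(+-)^s(+)^r,\qquad \kappa_\fin=(-+)^r(+-)^s.
\]
\end{definition}

Any front can be put in standard position by pulling its cusps outward with Reidemeister II moves, and this can be done away from a given pinch site. The same $r$ appears at both ends because the rotation number is zero. Sublinks of a front in standard position are in standard position.

The next result is the ruling decomposition of \cite{HR}, with the torus action taken into account. We give a proof in Section~\ref{ssec:match}. From now on we assume that every component of $\Lambda$ has an augmentation, so that $X(\Lambda)$ is nonempty.

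\begin{lemma}
\label{lem:strata}
Let $\Lambda$ be in standard position. Then $X(\Lambda)$ is filtered by invariant open subsets whose successive differences, called strata, have the following properties.
\begin{enumerate}
\item Each stratum is isomorphic to $\Gm^a\times\Aff^b$, and $m(\Lambda)=a+2b$ is the same for all strata.
\item For any pinch site, $\{f=0\}$ is a union of strata.
\item Fix a splitting, and let $x_i$ be the character of the $i$th factor of its torus. Each stratum either carries an invertible function of weight $x_i-x_j$ for some $i\neq j$, or has the form $V\times\bigoplus_{i<j}E_{ij}$. Here $V$ is a product of strata of the $X(\Lambda_i)$, and $E_{ij}$ is a representation with weights $\pm(x_i-x_j)$ and dimension
\[
\nu(\Lambda_i,\Lambda_j)=\tfrac12\bigl(m(\Lambda_i\cup\Lambda_j)-m(\Lambda_i)-m(\Lambda_j)\bigr).
\]
\end{enumerate}
\end{lemma}

By (1), the number of points of $X(\Lambda)$ over a finite field is a polynomial in the order of the field, and $m(\Lambda)$ is the sum of its largest and smallest exponents. We use this to define $m$ and $\nu$ for arbitrary diagrams. Multiplying a variety by a representation $E$ increases $m$ by $2\dim E$.

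\begin{definition}
The \textit{excess} of a class in $P_{\Gm}(X(\Lambda_1\cup\Lambda_2))$ is its $\alpha$-degree minus $\nu(\Lambda_1,\Lambda_2)$.
\end{definition}

By (P3), excess is preserved by stable isomorphisms. The only pure classes on $\Gm^a\times\Aff^b$ lie in degree $2a+2b$. Lemmas~\ref{lem:degree} and~\ref{lem:strata} therefore give the following.

\begin{corollary}
\label{cor:excess}
The space $P(X(\Lambda))$ vanishes in degrees below $m(\Lambda)$. Every nonzero class in $P_{\Gm}(X(\Lambda_1\cup\Lambda_2))$ has nonnegative excess.
\end{corollary}

\begin{example}
The two Hopf links of standard unknots will serve as running examples. For the negative Hopf link, with its two odd crossings, $X$ is a point and $m=\nu=0$. For the positive Hopf link we have $X=\mathcal{H}$. The strata are $\{a\ne0\}\cong\Gm^2$ and $\{a=0\}\cong\Aff^1$, so $m=2$ and $\nu=1$. Since $\mathcal{H}$ is open in $\Aff^2$, every nonzero pure class has $\alpha$-degree at least $2$ and hence positive excess. This is the phenomenon that we exploit in Section~\ref{ssec:test}.
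\end{example}

\subsection{Decomposable disks}
\label{ssec:disks}

To \textit{pinch} a front at a pinch site is to replace the two strands by a right cusp followed by a left cusp. A filling is \textit{decomposable} if it is built up from the empty link by Legendrian isotopies, births of split standard unknots, and saddles, each saddle being the inverse of a pinch. We regard fillings as surfaces in $B^4$. If a decomposable filling is a union of disks, then every saddle merges two components.

We recall the map induced by a saddle from $\Lambda_-$ up to $\Lambda_+$; see \cite[Section~6]{EHK} and \cite[Section~4]{CN}. A Reidemeister II move in the $xy$ projection creates two chords at the pinch site. One is a contractible chord $q$ with $\partial q=0$, and the differential of the other forces $\epsilon(q)=f(\epsilon)$. After an isotopy that makes $q$ simple, the cobordism map sends $q$ to the invertible variable attached to a new pair of base points. It sends every other chord to itself plus terms involving shorter chords. It therefore becomes an isomorphism when $q$ is made central and inverted.

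If the saddle merges two components, we conclude that there is a stable isomorphism
\begin{equation}
\label{eq:pinch}
X(\Lambda_-)\;\simeq\;\{f\neq0\}\subset X(\Lambda_+).
\end{equation}
Since $q$ is an even cycle, \eqref{eq:pinch} identifies each homotopy class on the left with an entire homotopy class in $X(\Lambda_+)$. It is equivariant for any splitting in which the two merging components belong to the same sublink, and it is compatible with passing to sublinks.

Composing these maps gives the augmentation $\epsilon_L$ of a decomposable union of disks $L$. Let $U_L\subset X(\Lambda)$ be its homotopy class. The variety of the standard unknot is a point, so \eqref{eq:pinch} shows that $U_L$ is open. We can now state the main result.

\begin{theorem}
\label{thm:invariance}
Let $L_0,L_1$ be decomposable disks filling a Legendrian knot $\Lambda$. Suppose that some diffeomorphism of $B^4$ restricts to the identity on the boundary and carries $L_0$ to $L_1$. Then $\epsilon_{L_0}$ and $\epsilon_{L_1}$ are homotopic.
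\end{theorem}

\noindent
The proof is given in Section~\ref{sec:invariance}. Both augmentations are in fact $\Z$-graded, and the degree-one part of a homotopy between them is a $\Z$-graded homotopy.

Attaching the trace of a Legendrian loop to a decomposable disk gives another decomposable disk. This yields the following consequence.

\begin{corollary}
If a loop of Legendrian knots based at $\Lambda$ is contractible as a loop of smooth knots, then its monodromy fixes the homotopy class of $\epsilon_L$ for every decomposable disk $L$.
\end{corollary}

\section{Braid Interpretation of the Augmentation Variety}
\label{sec:braid}

To bring smooth topology to bear on $X(\Lambda)$, we express its pure classes in terms of a braid.

Write $\Br_l$ for the braid group on $l$ strands and $\wri$ for the writhe. Products are written in the order in which the strands traverse the factors. In the positive generator $\sigma_i$, the strand that rises from position $i$ to position $i+1$ passes over the other. We include $\Br_l$ in $\Br_{l+1}$ by adding a top strand.

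Let $R=\C[x_1,\dots,x_l]$ with $\deg x_i=2$. The Rouquier complex of $\sigma_i$ is the multiplication map $R\otimes_{R^{s_i}}R\to R$, placed in degrees $0$ and $1$ with no shift of internal degree. The Rouquier complex $T_\beta$ of a braid is the tensor product of these complexes and their inverses. Put
\[
\mathsf{H}^h(\beta)=H^h\bigl(\Hom_{R\otimes R}(R,T_\beta)\bigr).
\]
This is the part of triply graded Khovanov--Rozansky homology in Hochschild degree zero \cite{Kh}. It is a graded $R$-module, and variables on the same component of the closure of $\beta$ act equally on it. We write $\mathsf{H}^h(\beta)_d$ for its part of internal degree $d$.

\begin{proposition}
\label{prop:braid}
Let $\Lambda$ be a $c$-component link in standard position. There is a braid $\beta\in\Br_l$ with closure $\Lambda$ and $\wri(\beta)-l=tb(\Lambda)$, together with isomorphisms
\[
\mathsf{H}^{l-c}(\beta)_d\;\cong\;P_T^{\,d+m(\Lambda)-tb(\Lambda)-c}(X(\Lambda))
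\]
under which the variable of each component acts as the corresponding generator of $H^*(BT)$.
\end{proposition}

\begin{example}
The modules $\mathsf{H}^0(\sigma_1^2)$ and $\mathsf{H}^0(\sigma_1^{-2})$ are free of rank one, generated in degrees $4$ and $-2$. The positive and negative Hopf links have $tb=0$ and $tb=-4$. The two generators thus correspond to a class of degree $4$ on $\mathcal{H}$ and a class of degree $0$ on a point.
\end{example}

The rest of this section proves Proposition~\ref{prop:braid}. The integers $n,r,s$ are those of the given front.

\subsection{From fronts to braids}
\label{ssec:tails}

In a sign sequence, write $+_i$ and $-_j$ for the $i$th $+$ and the $j$th $-$. An odd crossing is \textit{good} if its $+$ strand descends and \textit{bad} if its $+$ strand rises. In $\Br_l$, let $u_j=\sigma_j\sigma_{j+1}\cdots\sigma_{l-1}$; this lifts strand $j$ to the top, over all other strands.

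\begin{definition}
A \textit{tail} from a sign sequence $\kappa$ is a sequence $\omega$ of crossings leading from $\kappa$ to $\kappa_\fin$, in which each even crossing is given an exponent $\pm1$. Let $b(\omega)$ be the number of bad crossings. We define $\gamma_\omega\in\Br_{n+b(\omega)}$ by $\gamma_\emptyset=1$ and the following rule, where $q$ is a crossing and $\gamma_\omega\in\Br_l$:
\[
\gamma_{q\omega}=
\begin{cases}
\sigma_i^{\pm1}\gamma_\omega & \text{if $q$ exchanges $+_i$ and $+_{i+1}$,}\\
\gamma_\omega\sigma_j^{\pm1} & \text{if $q$ exchanges $-_j$ and $-_{j+1}$,}\\
\gamma_\omega & \text{if $q$ is good,}\\
(u_i\sigma_lu_i^{-1})\,\gamma_\omega\,(u_j\sigma_l^{-2}u_j^{-1}) & \text{if $q$ is a bad crossing of $+_i$ and $-_j$.}
\end{cases}
\]
\end{definition}

The crossings of $\Lambda$ form a tail $\omega_\Lambda$ from $\kappa_*$ with all exponents $+1$. Let $\beta_*\in\Br_n$ be the negative permutation braid that takes positions $1,\dots,r$ to $n,\dots,s+1$ and positions $r+1,\dots,n$ to $1,\dots,s$.

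\begin{lemma}
\label{lem:closure}
The braid $\beta=\beta_*\gamma_{\omega_\Lambda}$ on $l=n+b(\omega_\Lambda)$ strands has closure $\Lambda$, and $\wri(\beta)-l=tb(\Lambda)$.
\end{lemma}

\begin{proof}
Cut $\Lambda$ by a plane $x=\text{const}$. Within this plane, move the $+$ ends toward the viewer of the front and the $-$ ends away. Seen from the right, the part of $\Lambda$ to the left of the plane is now a tangle $S$ in a box. It enters at the $-$ ends and leaves at the $+$ ends, and the strip of the plane between the two rows of ends is the near face of the box.

Just after the left cusps we have $S=\beta_*$. Indeed, if we add the cusps from the outermost inward, each new arc is parallel to the near face, and so passes over the earlier arcs, descending relative to any that it crosses. An even crossing replaces $S$ by $S\sigma_i$ or $\sigma_jS$. At a good crossing the $+$ strand is in front, so $S$ is unchanged. A bad crossing differs by a crossing change from one with the $+$ strand in front. It therefore changes $S$ by a full twist of the ends $+_i$ and $-_j$ about the segment joining them in the near face, adding two negative crossings. Finally, the right cusps close $S$ as one closes a braid.

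It remains to check that the last case in the definition of $\gamma_{q\omega}$ realizes this full twist. Add trivial strands so that $S$ has $l$ strands, and replace $S$ by $u_j^{-1}Su_i$. This drags the two ends over the other strands and keeps the segment in the near face, so we may assume that $i=j=l$. Now close strand $l+1$ of $\sigma_l^{-2}S\sigma_l$. The two top ends of $S$ formed the rational tangle $\infty$. The three new crossings and the closing arc replace it by the rational tangle with fraction $1-\frac12=\frac12$, which is a full twist of these ends. The twist has the correct sign because the two arcs cross each other twice negatively.

For the writhe, let $v,g,b$ be the numbers of even, good, and bad crossings. The number of pairs consisting of a $-$ above a $+$ increases by $1$ at a good crossing and decreases by $1$ at a bad one. Comparing $\kappa_*$ with $\kappa_\fin$ gives $g-b=\binom r2+rs=-\wri(\beta_*)$. Hence
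\begin{equation}
\label{eq:tb}
tb(\Lambda)=v-g-b-n=v-2b-n-\tbinom r2-rs=\wri(\beta)-l.\qedhere
\end{equation}
\end{proof}

\subsection{Matchings}
\label{ssec:match}

A \textit{matching} $\pi$ is a bijection from the $n$ positions $-_j$ to the $n$ positions $+_i$, in which each of the $n$ resulting strands is labeled $\sA$ or $\sB$. It is \textit{compatible} with a sign sequence if the $+$ end of each $\sA$ strand lies above its $-$ end, and the $+$ end of each $\sB$ strand lies below its $-$ end. The left and right cusps of the front define matchings $\pi_*$ and $\pi_\fin$ compatible with $\kappa_*$ and $\kappa_\fin$.

\begin{definition}
The braid $\beta_\pi\in\Br_n$ realizes the bijection $\pi$ as follows. The $\sB$ strands pass over the $\sA$ strands. The $\sB$ strands by themselves form a positive permutation braid. The $\sA$ strands by themselves form a positive permutation braid times a negative full twist.
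\end{definition}

Thus $\beta_{\pi_*}=\beta_*$, and $\beta_{\pi_\fin}$ is the negative full twist on the first $r$ strands.

Let $\pi'$ be obtained from $\pi$ by exchanging the ends $+_i,+_{i+1}$ or the ends $-_j,-_{j+1}$. We call $\pi\to\pi'$ an \textit{ascent} in the following cases:
\begin{itemize}
\item the two strands have the same label, and $\pi$ preserves their order;
\item the ends are $+_i,+_{i+1}$, with labels $\sB,\sA$ in $\pi$;
\item the ends are $-_j,-_{j+1}$, with labels $\sA,\sB$ in $\pi$.
\end{itemize}
Exactly one of $\pi\to\pi'$ and $\pi'\to\pi$ is an ascent. For an ascent $\pi\to\pi'$, the definition gives
\begin{equation}
\label{eq:ascent}
\beta_{\pi'}=\beta_\pi\sigma_i\qquad\text{or}\qquad\beta_{\pi'}=\sigma_j\beta_\pi,
\end{equation}
according to the sign of the ends.

\begin{lemma}
\label{lem:coset}
Let $\pi$ be compatible with a sign sequence in which $-_j$ lies immediately above $+_i$. If $\pi$ joins these two ends, then $u_j^{-1}\beta_\pi u_i\in\Br_{n-1}$. Otherwise
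\[
u_j^{-1}\beta_\pi u_i\in\Br_{n-1}\sigma_{n-1}^{-1}\Br_{n-1}.
\]
\end{lemma}

\begin{proof}
Apart from a possible strand from $j$ to $i$, compatibility implies:
\begin{itemize}
\item[(i)] no $\sB$ strand runs from a position $\le j$ to a position $\ge i$;
\item[(ii)] no $\sA$ strand runs from a position $\ge j$ to a position $\le i$.
\end{itemize}
A strand from $j$ to $i$ must be labeled $\sB$, and by (i) it passes over every strand that it crosses. This proves the first statement.

For the second, set $S_{j,i}=u_j\Br_{n-1}\sigma_{n-1}^{-1}\Br_{n-1}u_i^{-1}$. We show that $\beta_\pi\in S_{j,i}$ for every matching satisfying (i) and (ii), by induction on the number of $\sA$ strands. For $p\neq j-1,j$ we have $u_j^{-1}\sigma_pu_j\in\Br_{n-1}$. By \eqref{eq:ascent}, we are therefore free to permute the starting positions below $j$, or those above $j$. The same holds for the ending positions below or above $i$.

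Suppose that there are no $\sA$ strands. Then (i) forces $j<i$, and $\beta_\pi=\beta_1\beta_2$, where $\beta_1$ involves only positions $>j$ and $\beta_2$ only positions $<i$. The braid $\beta_2$ commutes with $u_i$, and $\beta_1u_i$ involves only positions $>j$. Hence
\[
u_j^{-1}\beta_\pi u_i=(u_j^{-1}\beta_1u_iu_j)\,u_j^{-1}\beta_2
\]
has the required form.

For the inductive step, let $\rho=\sigma_1^{-1}\cdots\sigma_{n-1}^{-1}$, which lifts the bottom strand to the top under all the others. For $p\ge2$ we have $u_p^{-1}\rho\,u_{p-1}=\sigma_1^{-1}\cdots\sigma_{n-2}^{-1}$. It follows that
\[
\rho\,S_{j-1,i}=S_{j,i}\quad(j>1),\qquad S_{j,i+1}\,\rho=S_{j,i}\quad(i<n).
\]
By (ii), any $\sA$ strand starts below $j$ or ends above $i$.

In the first case we may assume that it starts at position $1$. Let $\pi'$ be obtained by moving its starting point to the top and relabeling it $\sB$. In $\beta_{\pi'}$ this strand lies under the other $\sB$ strands and over the $\sA$ strands. Preceding it by $\rho$ supplies its share of the negative full twist on the $\sA$ strands, so $\beta_\pi=\rho\beta_{\pi'}$. Moreover $\pi'$ satisfies (i) and (ii) for $(j-1,i)$.

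In the second case we may assume that the strand ends at position $n$. Move its endpoint to the bottom and relabel it $\sB$. Then $\beta_\pi=\beta_{\pi'}\rho$ for the same reason, and $\pi'$ satisfies (i) and (ii) for $(j,i+1)$.
\end{proof}

Matchings also have a geometric meaning. Let $\X$ be the stack of data $(V^\pm,F^\pm,d)$, where $V^+$ and $V^-$ are $n$-dimensional vector spaces with complete flags $F^+$ and $F^-$, and $d$ is an odd acyclic differential on $V^+\oplus V^-$. A matching $\pi$ defines a point of $\X$, in which $d$ sends the $+$ end of each $\sA$ strand to its $-$ end, and the $-$ end of each $\sB$ strand to its $+$ end.

Every point of $\X$ is isomorphic to exactly one of these. To see this, apply the Bruhat decomposition to the two isomorphisms $V^\pm/\ker d\to d(V^\pm)$, using the induced flags. The automorphism group $G_\pi$ is a semidirect product of $\Gm^n$ with a connected unipotent group, and we write $O_\pi=BG_\pi\subset\X$. If we interleave the two flags according to a sign sequence $\kappa$, then $d$ strictly lowers the resulting flag on a closed substack $\X_\kappa$. This is the union of the $O_\pi$ with $\pi$ compatible with $\kappa$.

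Suppose that $\pi\to\pi'$ is an ascent, and let $e,e'$ be the basis vectors at the lower and upper of the two ends. For each $a$, the substitution $e'\mapsto e'+ae$ extends to an automorphism of $(V^\pm,d)$ that preserves the other flag. So the projective line obtained by varying this one step of the flag meets $O_\pi$ in a single point, and the rest of it lies in $O_{\pi'}$. In particular $\dim G_{\pi'}=\dim G_\pi-1$. With \eqref{eq:ascent}, this gives
\begin{equation}
\label{eq:dim}
\dim G_{\pi_*}-\dim G_{\pi_\fin}=\wri(\beta_{\pi_\fin})-\wri(\beta_*)=rs-\tbinom r2.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:strata}]
Let $\widetilde X$ be the augmentation variety with a base point at every right cusp. By Section~\ref{ssec:comb}, it parametrizes sequences of points of $\X$ that start at the point $\pi_*$, change one step of a flag at each even crossing, stay in the appropriate $\X_\kappa$, and end in $O_{\pi_\fin}$. The torus $\Gm^n\subset G_{\pi_*}$ acts on $\widetilde X$, and $\Gm^n/T$ acts simply transitively on the values of the $n-c$ extra base points. Thus
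\begin{equation}
\label{eq:induce}
\widetilde X=\Gm^n\times^TX(\Lambda).
\end{equation}

Stratify $\widetilde X$ by the sequence of matchings. At an even crossing where an ascent is available, the value $a$ is free and the ascent occurs. At any other even crossing, exactly one value $a_0$ produces the inverse of an ascent, while the matching is unchanged if $a-a_0\ne0$. Here $a_0$ is a regular function of the earlier values, of the same weight as $a$. The requirements at odd crossings and right cusps depend only on the matchings. Hence each stratum is a product of copies of $\Aff^1$ and $\Gm$, whose coordinates $a$ and $a-a_0$ have the weights of the corresponding crossings. Ordering the strata lexicographically gives the filtration.

The number of $\Gm$ factors plus twice the number of $\Aff^1$ factors equals the number $v$ of even crossings plus the net number of ascents. By \eqref{eq:dim} this is $v+rs-\binom r2$. Passing to $X(\Lambda)$ removes $n-c$ factors of $\Gm$. This proves (1), and by \eqref{eq:tb},
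\begin{equation}
\label{eq:m}
m(\Lambda)=tb(\Lambda)+c+2\bigl(b(\omega_\Lambda)+rs\bigr).
\end{equation}

Statement (2) holds because $f\neq0$ exactly when the matching joins the two strands. For (3), consider the coordinates at crossings between different sublinks. If one of them is invertible, we are in the first case. Otherwise they span a representation $\bigoplus E_{ij}$, and setting them to zero gives the fixed locus $V$ of the stratum. The matching of a direct sum is the union of the matchings of the summands, so $V$ is a product of strata. The dimension of $E_{ij}$ is found by applying (1) to $\Lambda_i\cup\Lambda_j$.
\end{proof}

\subsection{The Hecke category}
\label{ssec:hecke}

Let $\mathcal{D}_l$ be the bounded derived category of mixed $\ell$-adic sheaves on the stack of $l$-dimensional vector spaces with two complete flags. It is monoidal under convolution $*$. For a permutation $w$, let $\Delta_w$ be the extension by zero of the constant sheaf on the cell of flags in relative position $w$. The unit is $\one=\Delta_e$, and we write $\Delta_i$ for $\Delta_{s_i}$. Write $\tw k$ for the shift and Tate twist $[2k](k)$.

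We use the following standard facts; see \cite{BY,WW}. The $\Delta_i$ are invertible and satisfy the braid relations, so they define an object $\Delta_\beta$ for each braid $\beta$. For the positive permutation braid of $w$ this is $\Delta_w$. The inverse $\Delta_w^{-1}$ is the $*$-extension of the constant sheaf from the cell of $w^{-1}$, twisted by $\tw{\text{length of }w}$. There is a monoidal functor $\mathcal{D}_l\to\mathcal{D}_{l+1}$, given by pulling back to the locus where the two hyperplanes agree and extending by zero. We suppress it from the notation.

Set $\tau(\K)=\Hom^*(\one,\K)$, computed over $\kk$ and equipped with its Frobenius action. Invertibility gives $\tau(\K*\Delta_\beta)\cong\tau(\Delta_\beta*\K)$. The monoidal equivalence between graded sheaves on this stack and complexes of Soergel bimodules \cite[Section~4]{HL} takes $\Delta_\beta$ to $T_\beta$. It gives $R$-linear isomorphisms
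\begin{equation}
\label{eq:soergel}
\mathsf{H}^h(\beta)_d\;\cong\;\text{the weight $d$ part of }\tau^{h+d}(\Delta_\beta).
\end{equation}

Restricting $\Delta_l^{-1}\in\mathcal{D}_{l+1}$ to the two cells of its support gives an exact triangle
\begin{equation}
\label{eq:triangle}
\Delta_l\tw1\longrightarrow\Delta_l^{-1}\longrightarrow\operatorname{Cone}\bigl(\one\xrightarrow{\,x_l-x_{l+1}\,}\one\tw1\bigr),
\end{equation}
and there is a similar triangle for every generator.

\begin{lemma}
\label{lem:markov}
For $\K\in\mathcal{D}_l$ we have $\tau(\K*\Delta_l^{-1})=0$. There is also a natural isomorphism $\tau(\K*\Delta_l)\cong\tau(\K)[-1]$, where the right side is computed in $\mathcal{D}_l$.
\end{lemma}

\begin{proof}
The first group is $\Hom^*(\Delta_l,\K)$, which vanishes because the cell of $s_l$ misses the support of $\K$. The second is $\Hom^*(\Delta_l^{-1},\K)$. In $\mathcal{D}_{l+1}$ we have $\Hom^*(\one,\K)=\tau(\K)[x_{l+1}]$. Multiplication by $x_l-x_{l+1}$ on this module is injective with cokernel $\tau(\K)$, so the result follows from \eqref{eq:triangle}.
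\end{proof}

Let $\mathcal{D}(\X)$ be the corresponding category of sheaves on $\X$, and let $\Delta_\pi$ be the extension by zero of the constant sheaf on $O_\pi$. The groups $G_\pi$ are connected. Hence, over $\kk$, every object is an iterated extension of shifts of those $\Delta_\pi$ for which its stalk on $O_\pi$ is nonzero. The category $\mathcal{D}_n$ acts on $\mathcal{D}(\X)$, on the left through $F^-$ and on the right through $F^+$. For an ascent $\pi\to\pi'$, the description of the projective line in Section~\ref{ssec:match} gives
\begin{equation}
\label{eq:ascent2}
\Delta_{\pi'}\cong\Delta_\pi*\Delta_i\qquad\text{or}\qquad\Delta_{\pi'}\cong\Delta_j*\Delta_\pi.
\end{equation}

\begin{proposition}
\label{prop:psi}
There is an exact functor $\Psi\co\mathcal{D}(\X)\to\mathcal{D}_n$ with natural isomorphisms
\[
\Psi(\K*\G)\cong\K*\Psi(\G),\qquad\Psi(\G*\Delta_i)\cong\Psi(\G)*\Delta_i,
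\]
such that $\Psi(\Delta_\pi)\cong\Delta_{\beta_\pi}$ for all $\pi$. Moreover, $\tau(\Delta_{\beta_\pi})=0$ for every $\pi\neq\pi_\fin$ that is compatible with $\kappa_\fin$.
\end{proposition}

\begin{proof}
Let $\mathcal{Z}$ be the stack of $n$-dimensional spaces $V$ with two flags $F,F'$, a decomposition $V=A\oplus B$, and a unipotent automorphism $u$ of $B$. Map $\mathcal{Z}$ to $\X$ by taking $V^\pm=V$, $F^-=F$, $F^+=F'$, and
\[
d|_{V^+}=1_A\oplus0,\qquad d|_{V^-}=0\oplus u.
\]
Let $\Phi\co\mathcal{D}(\X)\to\mathcal{D}_n$ be pullback to $\mathcal{Z}$ followed by pushforward with compact supports along the map that remembers $(V,F,F')$. The flags play no part in the choice of $(A,B,u)$, so by base change $\Phi$ commutes with both actions of $\mathcal{D}_n$. Let $w_0$ be the longest permutation, and set $\Psi(\G)=\Phi(\G)*\Delta_{w_0}^{-2}$. Since the full twist is central in $\Br_n$, this has the stated compatibilities.

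By \eqref{eq:ascent} and \eqref{eq:ascent2}, it suffices to compute $\Psi(\Delta_\pi)$ for one matching with each number $k$ of $\sA$ strands. Choose $\pi$ so that the $\sA$ strands run from the bottom $k$ positions to the top $k$ positions, and the order of strands with the same label is preserved. Then $\beta_\pi=\rho^k$, with $\rho$ as in the proof of Lemma~\ref{lem:coset}.

A point of $\mathcal{Z}$ over $O_\pi$ consists of $(A,B,u)$, a flag on $A$, and a flag $E$ on $B$. The flag $F$ is the flag on $A$ followed by $E$, and $F'$ is $uE$ followed by the flag on $A$. Let $F''$ be $E$ followed by the flag on $A$. Then $(F,F'')$ is an arbitrary pair of flags whose relative position is the permutation $w$ underlying $\pi$, and this pair determines $A$ and $B$. Hence
\[
\Phi(\Delta_\pi)\cong\Delta_w*\U_{n-k},
\]
where $\U_p\in\mathcal{D}_p$ is the pushforward with compact supports of the constant sheaf along $(E,u)\mapsto(E,uE)$. By Proposition~\ref{prop:twist} in Appendix~A, $\U_p$ is the object of the positive full twist on $p$ strands. So $\Phi(\Delta_\pi)$ is the object of the braid $\rho^{k-n}$. The full twist on $n$ strands is $\rho^{-n}$, and therefore $\Psi(\Delta_\pi)\cong\Delta_{\rho^k}$.

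For the last statement, consider a point of $\mathcal{Z}$ with $F=F'$ that lies over $\X_{\kappa_\fin}$. Since $+_p$ and $-_p$ are adjacent in $\kappa_\fin$, both $1_A\oplus0$ and $0\oplus u$ preserve $F$. Their sum is invertible, so one of them is nonzero on each $F_p/F_{p-1}$. The matching thus joins $-_p$ to $+_p$ for all $p$, and so it is $\pi_\fin$.

For any other $\pi$ compatible with $\kappa_\fin$, it follows that $\Phi(\Delta_\pi)$ has zero stalk on the identity cell. It is therefore built from the $\Delta_w$ with $w\ne e$. For such $w$,
\[
\tau(\Delta_w*\Delta_{w_0}^{-2})=\Hom^*(\Delta_{w_0},\Delta_{w_0w^{-1}}^{-1})=0,
\]
because the support of the second argument misses the open cell.
\end{proof}

\subsection{Comparison along a tail}
\label{ssec:compare}

For a tail $\omega$ and $\K\in\mathcal{D}_n$, set
\[
\tau_\omega(\K)=\tau(\K*\Delta_{\gamma_\omega})[b(\omega)].
\]
If $q$ is good then $\tau_{q\omega}=\tau_\omega$. If $q$ is even then $\tau_{q\omega}(\K)$ is $\tau_\omega(\K*\Delta_i^{\pm1})$ or $\tau_\omega(\Delta_j^{\pm1}*\K)$. The next lemma treats the remaining case.

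\begin{lemma}
\label{lem:bad}
Let $q\omega$ be a tail from $\kappa$ with $q$ bad. There is a natural transformation $\tau_\omega\tw1\to\tau_{q\omega}$ with the following property for every $\pi$ compatible with $\kappa$. If $\pi$ joins the two ends that cross at $q$, then $\tau_{q\omega}(\Delta_{\beta_\pi})=0$. Otherwise the transformation is an isomorphism on $\Delta_{\beta_\pi}$.
\end{lemma}

\begin{proof}
Let $\gamma_\omega\in\Br_l$. Put $\K'=\Delta_{u_j}^{-1}*\K*\Delta_{u_i}$ and $\gamma=u_i^{-1}\gamma_\omega u_j$, and define
\[
\tau^{(k)}(\K)=\tau(\Delta_l^{-k}*\K'*\Delta_l*\Delta_\gamma)[b(\omega)+1].
\]
Then $\tau^{(2)}\cong\tau_{q\omega}$, and $\tau^{(0)}\cong\tau_\omega$ by Lemma~\ref{lem:markov}. Convolving \eqref{eq:triangle} with $\Delta_l^{-1}$ gives a transformation $\tau^{(0)}\tw1\to\tau^{(2)}$ that is an isomorphism wherever $\tau^{(1)}$ vanishes.

If $\pi$ joins the two ends, then $u_j^{-1}\beta_\pi u_i$ commutes with $\sigma_l$ by Lemma~\ref{lem:coset}. The braid computing $\tau^{(2)}$ then contains $\sigma_l$ only once, with exponent $-1$, and so $\tau^{(2)}(\Delta_{\beta_\pi})=0$ by Lemma~\ref{lem:markov}.

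Otherwise, combine Lemma~\ref{lem:coset} with the identity
\[
(\sigma_n\cdots\sigma_l)^{-1}\sigma_{n-1}^{-1}(\sigma_n\cdots\sigma_l)=(\sigma_{n-1}\cdots\sigma_{l-1})\,\sigma_l^{-1}(\sigma_{n-1}\cdots\sigma_{l-1})^{-1}.
\]
This shows that $\sigma_l^{-1}u_j^{-1}\beta_\pi u_i\sigma_l\in\Br_l\sigma_l^{-1}\Br_l$. Hence $\tau^{(1)}(\Delta_{\beta_\pi})=0$.
\end{proof}

\begin{lemma}
\label{lem:null}
Let $\omega$ be a tail from $\kappa$. Let $\pi$ be compatible with $\kappa$ and have $k<r$ strands labeled $\sA$. Then:
\begin{enumerate}
\item $\tau_\omega(\Delta_{\beta_\pi})=0$;
\item $\tau_\omega(\Delta_{\beta_{\tilde\pi}})=0$ for any $\tilde\pi$ obtained from $\pi$ by relabeling one $\sB$ strand as $\sA$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $k$. For fixed $k$ we first prove (1), by induction on the length of $\omega$. The empty tail is covered by Proposition~\ref{prop:psi}. Consider a tail $q\omega$.

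Suppose that $q$ is even, and let $\pi'$ be obtained by exchanging its two ends. Then $\pi'$ is also compatible with $\kappa$. By \eqref{eq:ascent} and \eqref{eq:triangle}, the convolution of $\Delta_{\beta_\pi}$ with either power $\pm1$ of the generator is built from twists of $\Delta_{\beta_\pi}$ and $\Delta_{\beta_{\pi'}}$, so induction applies. If $q$ is odd and $\pi$ does not join its ends, then $\pi$ remains compatible after $q$, and we use induction together with Lemma~\ref{lem:bad}. If $\pi$ joins the ends and $q$ is bad, Lemma~\ref{lem:bad} gives the vanishing directly. Finally, if $\pi$ joins the ends and $q$ is good, then the joining strand is labeled $\sA$. Relabeling it $\sB$ gives a matching compatible with the sign sequence after $q$, and we apply (2) for $k-1$.

We now deduce (2) from (1). Let $\kappa^k_*,\pi_*^k$ be defined like $\kappa_*,\pi_*$ with $k$ in place of $r$. We can transform $(\kappa,\pi)$ into $(\kappa_*^k,\pi_*^k)$ by exchanging adjacent ends of the same sign, and by raising a $+$ end past a $-$ end to which it is not joined. To do so, first move the $+$ ends of the $\sA$ strands to the top and their $-$ ends to the bottom, in nested order. Next take the lowest remaining $-$ end, move its partner below the other $+$ ends, and raise past it any of those that lie beneath it. Repeat with the remaining $\sB$ strands.

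Reversing this process gives a sequence $\omega_0$ of even and good crossings from $\kappa_*^k$ to $\kappa$. It carries some matching $\tilde\pi_0$ to $\tilde\pi$, where $\tilde\pi_0$ is $\pi_*^k$ with one $\sB$ strand relabeled. By \eqref{eq:ascent}, we can choose the exponents in $\omega_0$ so that
\[
\tau_\omega(\Delta_{\beta_{\tilde\pi}})\cong\tau_{\omega_0\omega}(\Delta_{\beta_{\tilde\pi_0}}).
\]
But $\beta_{\tilde\pi_0}=\beta_{\pi_*^k}$, since both are the negative permutation braid of the same permutation. So the right side vanishes by (1).
\end{proof}

Let $\omega$ be a tail from $\kappa$ with all exponents $+1$, and let $\G\in\mathcal{D}(\X)$ be supported on $\X_\kappa$. We transport $\G$ along $\omega$. At an even crossing we convolve with $\Delta_i$ on the right or $\Delta_j$ on the left. At an odd crossing from $\kappa$ to $\kappa'$ we restrict to $\X_\kappa\cap\X_{\kappa'}$. Call the result $\G_\omega$.

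\begin{lemma}
\label{lem:transport}
There is an isomorphism, natural in $\G$,
\[
\tau_\omega(\Psi\G)\cong H^*(O_{\pi_\fin},\G_\omega)\tw{b(\omega)+\tbinom r2}.
\]
\end{lemma}

\begin{proof}
We use induction on the length of $\omega$. Suppose first that $\omega$ is empty. The orbit $O_{\pi_\fin}$ is open in $\X_{\kappa_\fin}$, and by Proposition~\ref{prop:psi} we may replace $\G$ by the extension by zero of its restriction to this orbit. Sheaves on $O_{\pi_\fin}$ and sheaves on the identity cell are both equivalent to sheaves on $B\Gm^n$. So $\G=\K*\Delta_{\pi_\fin}$, where $\K$ is supported on the identity cell and has the same cohomology as $\G|_{O_{\pi_\fin}}$. Let $w$ be the longest permutation of the first $r$ positions. Then
\[
\tau(\Psi\G)=\tau(\K*\Delta_w^{-2})=\Hom^*(\Delta_w,\K*\Delta_w^{-1})=H^*(O_{\pi_\fin},\G)\tw{\tbinom r2},
\]
by the description of $\Delta_w^{-1}$ as a $*$-extension.

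Now consider a tail $q\omega$. If $q$ is even, apply Proposition~\ref{prop:psi}. If $q$ is odd, let $\G^\circ\to\G\to\G'$ be the triangle in which $\G'$ is the restriction to $\X_\kappa\cap\X_{\kappa'}$. Then $\G^\circ$ is built from matchings that join the two ends at $q$, and $\G'$ from matchings that do not.

If $q$ is bad, Lemma~\ref{lem:bad} gives
\[
\tau_{q\omega}(\Psi\G)\cong\tau_{q\omega}(\Psi\G')\cong\tau_\omega(\Psi\G')\tw1.
\]
If $q$ is good, we need $\tau_\omega(\Psi\G^\circ)=0$. This follows from Lemma~\ref{lem:null}(2) for matchings with at most $r$ strands labeled $\sA$. The number of such strands is the rank of $d|_{V^+}$, which is locally constant on $\X$ and unchanged by transport. We therefore read the lemma as a statement about sheaves on the component of $\X$ where this rank is $r$, which is the only case we use.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:braid}]
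Take $\beta$ as in Lemma~\ref{lem:closure}, and apply Lemma~\ref{lem:transport} to $\G=\Delta_{\pi_*}$ and $\omega=\omega_\Lambda$. Write $b=b(\omega)$, $G_0=G_{\pi_*}$, and $G_1=G_{\pi_\fin}$.

Let $Q\to\widetilde X$ be the $G_1$-torsor of identifications of the final point of a sequence with $\pi_\fin$. The group $G_0$ also acts freely on $Q$, and the definition of transport gives $H^*(O_{\pi_\fin},\G_\omega)=H^*_{G_1,c}(Q/G_0)$. For a free action of $G_i$, equivariant cohomology with compact supports is that of the quotient, shifted by $[-n]\tw{n-\dim G_i}$. Computing $H^*_{G_0\times G_1,c}(Q)$ in two ways, we find that
\[
H^*(O_{\pi_\fin},\G_\omega)\cong H^*_{G_0,c}(\widetilde X)\tw{\dim G_0-\dim G_1}.
\]
By \eqref{eq:induce}, we have $H^*_{G_0,c}(\widetilde X)=H^*_{T,c}(X(\Lambda))[c-n]$. Using \eqref{eq:dim} and $l=n+b$, we obtain
\[
\tau(\Delta_\beta)\cong H^*_{T,c}(X(\Lambda))[c-l]\tw{b+rs}.
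\]

Now take the weight $d$ part in degree $l-c+d$. By \eqref{eq:soergel} and \eqref{eq:m}, this is the required isomorphism. The Chern classes of the flag $F^-$ act on $\Delta_{\pi_*}$. On the left they become the variables of the first $n$ strands, and on the right they become the equivariant parameters. So the isomorphism is linear, by naturality in Lemma~\ref{lem:transport}.
\end{proof}

\section{Proof of Smooth Invariance}
\label{sec:invariance}

In this section we prove Theorem~\ref{thm:invariance}. Section~\ref{ssec:smooth} produces pure classes of small degree from smooth disks, Section~\ref{ssec:test} constructs the test links, and Section~\ref{ssec:copies} combines the two.

\subsection{Pure classes from smooth disks}
\label{ssec:smooth}

Fix $N\geq2$ and a polynomial $W$ with $W'(x)=x^N-1$. For a Soergel bimodule $M$, write $x_i$ and $x_i'$ for the left and right actions. Let $H_N(M)$ be the homology of $M\otimes\bigwedge[\theta_1,\dots,\theta_l]$ with respect to
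\[
\sum_i(x_i-x_i')\frac{\partial}{\partial\theta_i}+\sum_i\frac{W(x_i)-W(x_i')}{x_i-x_i'}\,\theta_i.
\]
It has an increasing filtration by degree, where $\deg\theta_i=1-N$. Applying $H_N$ to the terms of $T_\beta$ gives Gornik's deformation \cite{Go} of the $\mathfrak{sl}(N)$ complex of Khovanov and Rozansky \cite{KR}; see \cite{Kh,We,Ra2} for the translation to bimodules. Shift the homological degree by $-\wri(\beta)$ and the filtration by $(N-1)\wri(\beta)$. The homology is then a filtered link invariant, with the following properties \cite{Go,Lo,Wu}; see also \cite{ETW}.
\begin{itemize}
\item[(G1)] The associated graded of $H_N(M)$ is the corresponding homology for the homogeneous potential with $W'(x)=x^N$.
\item[(G2)] The homology of a link is a sum of lines, one for each coloring of the components by $N$th roots of unity. The variable of a component acts on such a line by its color.
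\item[(G3)] An oriented cobordism $\Sigma$ with no closed components induces a map that preserves homological degree and raises filtration by at most $-(N-1)\chi(\Sigma)$. Its matrix entry between two colorings is nonzero exactly when they extend to a coloring of the components of $\Sigma$.
\end{itemize}

Identify $\Hom_{R\otimes R}(R,M)$ with the elements of $M$ killed by every $x_i-x_i'$. Multiplication by $\theta_1\cdots\theta_l$ defines an $R$-linear chain map
\begin{equation}
\label{eq:toN}
\Hom_{R\otimes R}(R,T_\beta)\longrightarrow H_N(T_\beta).
\end{equation}
It takes the part of degree at most $d$ to filtration level $d+(N-1)(\wri(\beta)-l)$.

For fixed $\beta$ and $d$, this is an isomorphism onto that filtration level once $N$ is large. Indeed, omitting a $\theta_i$ raises the degree by $N-1$, and the differential for the homogeneous potential has degree $N+1$. So in this range every chain is a multiple of $\theta_1\cdots\theta_l$ and there are no boundaries. The claim then follows from (G1).

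\begin{proposition}
\label{prop:smooth}
Let $\Lambda$ be a link in standard position with a splitting, and suppose that each of its $c$ components has $tb=-1$. Suppose that the components bound smoothly embedded disks in $B^4$ that meet only in transverse double points, $p_+$ of which are positive, and that disks belonging to the same sublink are disjoint. Then there exist:
\begin{itemize}
\item a point $z\in\C^c$ with $z_i=z_j$ exactly when components $i$ and $j$ lie in the same sublink;
\item a homogeneous class $\xi\in P_T(X(\Lambda))$ of degree at most $m(\Lambda)+2p_+$ that is nonzero modulo the maximal ideal of $z$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $p_-$ be the number of negative double points, and take $\beta\in\Br_l$ from Proposition~\ref{prop:braid}. Then
\[
\wri(\beta)-l=tb(\Lambda)=2p_+-2p_--c.
\]
Take $N$ large, and let $z$ color the sublinks by distinct $N$th roots of unity.

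Remove a small ball around each double point and around one further point of each disk, and join these balls by tubes that miss the disks. What remains is a cobordism $\Sigma$ with $\chi(\Sigma)=-2p_+-2p_-$. It runs from a split union of $p_+$ positive Hopf links, $p_-$ negative Hopf links, and $c$ unknots to $\Lambda$. The coloring $z$ extends uniquely over $\Sigma$, and gives different colors to the two components of each Hopf link.

Present the split union by a braid $\beta'$ made of copies of $\sigma_1^{2}$, $\sigma_1^{-2}$, and single strands. Take the product of the generators of the modules $\mathsf{H}^0$ of these pieces, as in the example after Proposition~\ref{prop:braid}. This class has degree $d=4p_+-2p_-$. After $x_1-x_2$ is inverted, $T_{\sigma_1^{\pm2}}$ is homotopy equivalent to $R$, and \eqref{eq:toN} becomes the quotient by $W'(x_1)$ and $W'(x_2)$. Hence the image of our class under \eqref{eq:toN} has a nonzero component at the coloring induced by $z$.

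Apply the map of $\Sigma$. By (G3) we obtain a class in the homology of $\Lambda$ with nonzero component at $z$. Its homological degree is $-\wri(\beta')=2p_--2p_+$, which is degree $l-c$ before the shift by $\wri(\beta)$. Its filtration level is at most
\[
d+(N-1)(-4p_--c)+(N-1)(2p_++2p_-)=d+(N-1)(\wri(\beta)-l).
\]
Since $N$ is large, this class is the image of a sum of homogeneous elements of $\mathsf{H}^{l-c}(\beta)$ of degree at most $d$. One of them has nonzero component at $z$, and by (G2) it is nonzero modulo the maximal ideal of $z$. Under Proposition~\ref{prop:braid} it corresponds to a pure class of degree at most
\[
d+m(\Lambda)-tb(\Lambda)-c=m(\Lambda)+2p_+.\qedhere
\]
\end{proof}

\subsection{Test links}
\label{ssec:test}

Recall that $U_L\subset X(\Lambda)$ is the open set of augmentations homotopic to $\epsilon_L$.

\begin{proposition}
\label{prop:test}
Let $L$ be a decomposable union of disks filling a link $\Lambda$. There is a Legendrian link $\eta$ in the complement of $\Lambda$ with the following properties.
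\begin{enumerate}
\item By itself, $\eta$ is a split union of standard unknots. It bounds disjoint smooth disks in $B^4\setminus L$.
\item If $\xi\in P_{\Gm}(X(\Lambda\cup\eta))$ has excess zero, then its restriction to the fixed locus lies in $\bigl(P(U_L)\otimes P(X(\eta))\bigr)[\alpha]$.
\end{enumerate}
\end{proposition}

\noindent
We call $\eta$ a \textit{test link} for $L$.

\begin{proof}
We build $\eta$ while moving up through $L$, starting with the empty link. During an isotopy of $\Lambda$ we carry $\eta$ along by an ambient contact isotopy, and (2) persists by Section~\ref{ssec:var}. A birth can be performed in a small ball away from $\Lambda\cup\eta$, and then it does not change the varieties.

Now consider a saddle from $\Lambda_-$ to $\Lambda_+$, and let $\eta_-$ be the link constructed so far. The saddle is attached along a Legendrian arc joining two cusps. Perturb $\eta_-$ off this arc and extend the cusps along it until they nearly touch. The saddle then takes place in a small ball that misses $\eta_-$. Let $\mu$ be the meridian of the resulting pinch site of $\Lambda_+$, drawn inside this ball, and set $\eta_+=\eta_-\cup\mu$. Just below the saddle, $\mu$ bounds a disk in the ball that misses $\Lambda_-$. This gives (1).

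For (2), put $\Lambda_+\cup\eta_-$ in standard position, keeping the pinch site. Set
\[
Y=X(\Lambda_+\cup\eta_-),\qquad Z=\{f=0\}\subset Y,\qquad\nu=\nu(\Lambda_+,\eta_-).
\]
By Lemma~\ref{lem:meridian}, the variety $Y_+=X(\Lambda_+\cup\eta_+)$ is the union of the closed set $Z\times\mathcal{H}$ and its open complement $(Y\setminus Z)\times\Aff^1$. Here $\Gm$ acts on the coordinates $a,b$ with weights $\pm1$. The varieties $Y_+$ and $Y$ have the same fixed locus. Counting points shows that $m$ is larger by $2$ for $Y_+$ than for $Y$, so $\nu(\Lambda_+,\eta_+)=\nu+1$.

Let $\xi\in P_{\Gm}(Y_+)$ have excess zero, so that its $\alpha$-degree is $\nu+1$. By Lemma~\ref{lem:strata}, $Z\times\mathcal{H}$ is filtered with differences $W\times\mathcal{H}$, where $W$ is a stratum of $Y$. Since $\mathcal{H}$ is open in a two-dimensional representation, Lemma~\ref{lem:degree} shows that every nonzero pure class on $Z\times\mathcal{H}$ has $\alpha$-degree at least $\nu+2$. Therefore $\xi$ restricts to zero there.

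By (P1) and (P3), $\xi$ comes from a class $\xi'\in P_{\Gm}(Y\setminus Z)$ of $\alpha$-degree $\nu$. By \eqref{eq:pinch}, $Y\setminus Z$ is stably isomorphic to $X(\Lambda_-\cup\eta_-)$. Both $Y\setminus Z$ and its fixed locus are nonempty unions of strata, so they have the same values of $m$ as $Y$ and its fixed locus. Hence $\xi'$ corresponds to a class of excess zero on $X(\Lambda_-\cup\eta_-)$. By induction, its restriction comes from the homotopy class of the augmentation induced on $\Lambda_-$. Under \eqref{eq:pinch} this is the homotopy class of the augmentation induced on $\Lambda_+$.
\end{proof}

\subsection{Parallel copies}
\label{ssec:copies}

\begin{proof}[Proof of Theorem~\ref{thm:invariance}]
Let $\eta_0,\eta_1$ be test links for $L_0,L_1$, perturbed to be disjoint. By hypothesis, each of them bounds disjoint smooth disks in the complement of $L_1$. Make these two families of disks transverse to each other, and let $p_+$ be the number of positive intersections between them.

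For $k\geq1$, let $\Lambda_1,\dots,\Lambda_k$ be Legendrian pushoffs of $\Lambda$ in a small neighborhood of $\Lambda$. They have pairwise linking number $tb(\Lambda)=-1$. They therefore bound disks in a thin neighborhood of $L_1$, any two of which meet in a single negative point. Consider the link
\[
J=\Lambda_1\cup\dots\cup\Lambda_k\cup\eta_0\cup\eta_1
\]
with its splitting into these $k+2$ sublinks. Its components bound disks with exactly $p_+$ positive double points, whatever the value of $k$. Put $J$ in standard position, and write $U_0,U_1\subset X(\Lambda_i)$ for the open sets that correspond to $U_{L_0},U_{L_1}$.

Let $T'\subset T$ be the torus of the splitting, with $H^*(BT')=\C[x_1,\dots,x_k,y_0,y_1]$. Its fixed locus is
\[
X'=X(\Lambda_1)\times\dots\times X(\Lambda_k)\times X(\eta_0)\times X(\eta_1).
\]
Take $z$ and $\xi$ from Proposition~\ref{prop:smooth}. Restricting $\xi$ to $X'$ and to $T'$ gives a polynomial
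\[
F\in P(X')[x_1,\dots,x_k,y_0,y_1].
\]

We first show that $F\neq0$. At each point of $X(J)\setminus X'$, some chord between different sublinks has nonzero value, and the weight of this chord does not vanish at $z$. Hence restriction to $X'$ becomes an isomorphism after localizing at $z$, and $\xi|_{X'}$ is nonzero modulo the maximal ideal of $z$. Now $T$ acts trivially on each $X(\Lambda_i)$, and $X(\eta_0)$ and $X(\eta_1)$ are stably isomorphic to points. So $P_T(X')$ is free, and $P_{T'}(X')$ is its specialization to the Lie algebra of $T'$. This Lie algebra contains $z$, and it follows that $F\ne0$.

Let $\delta$ be the degree of $F$ as a polynomial, and let $\nu_{\mathrm{tot}}$ be the sum of $\nu$ over all pairs of the $k+2$ sublinks. By Lemma~\ref{lem:strata}(3), the sum of $m$ over the sublinks is $m(J)-2\nu_{\mathrm{tot}}$. By Corollary~\ref{cor:excess}, $P(X')$ vanishes below this degree. Since $\xi$ has degree at most $m(J)+2p_+$, we obtain
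\begin{equation}
\label{eq:upper}
\delta\le\nu_{\mathrm{tot}}+p_+.
\end{equation}

We next bound $\delta$ from below. Let $F_\delta$ be the part of $F$ of polynomial degree $\delta$. Choose two of the sublinks, $J_1$ and $J_2$, and let $\alpha$ be the difference of their variables. Use $\alpha$ in place of the variable of $J_1$ as a polynomial generator. The restriction to $X'$ factors through the fixed locus of $\ker\alpha$, which is the product of $X(J_1\cup J_2)$ with the varieties of the remaining sublinks.

Expand $F$ in monomials in the other variables and in a basis of pure classes for the remaining sublinks. By (P2), each coefficient is the restriction of a class in $P_{\Gm}(X(J_1\cup J_2))$. If such a coefficient contributes a term with $\alpha^d$ to $F_\delta$, then its $\alpha$-degree is exactly $d$, since $\delta$ is maximal. Corollary~\ref{cor:excess} and Proposition~\ref{prop:test} now give:
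\begin{enumerate}
\item $F_\delta$ is divisible by $\alpha^{\nu(J_1,J_2)}$;
\item if $(J_1,J_2)=(\Lambda_i,\eta_a)$ with $a\in\{0,1\}$, then the coefficient of $\alpha^{\nu(J_1,J_2)}$ in $F_\delta$ has its $i$th tensor factor in $P(U_a)$.
\end{enumerate}

Suppose that $\epsilon_{L_0}$ and $\epsilon_{L_1}$ are not homotopic. Then $U_0$ and $U_1$ are disjoint open sets, and by (P1) the sum $P(U_0)+P(U_1)\subset P(X(\Lambda_i))$ is direct. For each $i$, choose a basis of $P(X(\Lambda_i))$ that contains bases of both summands. Together with bases for $\eta_0$ and $\eta_1$, these give a basis of $P(X')$.

Let $G$ be a nonzero coefficient of $F_\delta$ in this basis. It is a polynomial of degree $\delta$. For each $i$, the $i$th factor of the corresponding basis vector lies outside $P(U_a)$ for at least one $a$. By (1) and (2), $G$ is then divisible by $(x_i-y_a)^{\nu(\Lambda_i,\eta_a)+1}$. The linear forms $\alpha$ for different pairs of sublinks are relatively prime, so
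\[
\delta\ge\nu_{\mathrm{tot}}+k.
\]
For $k>p_+$ this contradicts \eqref{eq:upper}.
\end{proof}

\begin{remark}
The proof uses the diffeomorphism only to move the disks bounded by $\eta_0$. It therefore shows more: if $\epsilon_{L_0}$ and $\epsilon_{L_1}$ are not homotopic, then no smooth slice disk for $\Lambda$ has a complement in which both $\eta_0$ and $\eta_1$ are slice.
\end{remark}

\section*{Appendix A: Unipotent Matrices and the Full Twist}

\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

Recall that $\U_p\in\mathcal{D}_p$ is the pushforward with compact supports of the constant sheaf along $(F,u)\mapsto(F,uF)$, where $F$ is a flag in a $p$-dimensional space $V$ and $u$ is unipotent. The relation between unipotent elements and the full twist goes back to a point count of Kawanaka. It is studied in \cite{Tr} and, for monodromic sheaves, in \cite{BT}. We give a direct proof of the version that we need.

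\begin{proposition}
\label{prop:twist}
We have $\U_p\cong\Delta_{w_0}*\Delta_{w_0}$.
\end{proposition}

For $\K\in\mathcal{D}_p$, let $t(\K)$ be the stalk of $\U_p*\K$ on the identity cell. For a fixed flag $F$, this is the cohomology with compact supports of the unipotent variety with coefficients in $u\mapsto\K(uF,F)$.

\begin{lemma}
\label{lem:unip}
We have $t(\Delta_w^{-1})=0$ for every $w\neq e$.
\end{lemma}

\begin{proof}
If we also integrate over $F$, we obtain a complex that vanishes exactly when $t(\K)$ does, as one sees from its top cohomology group. This complex is the same for $\K*\K'$ and $\K'*\K$. So in proving vanishing we may permute factors cyclically.

Let $H=F_{p-1}$ and $H'=F_{p-2}$. If $w$ fixes $p$, then only those $u$ that preserve $H$ contribute. The unipotent extensions of $u|_H$ form an affine space, and we conclude by induction on $p$. Otherwise $w$ has a reduced word that contains $s_{p-1}$ once. It thus suffices to show that $t(\Delta_{p-1}^{-1}*\K)=0$ for all $\K\in\mathcal{D}_{p-1}$.

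The stalk of $\Delta_{p-1}^{-1}*\K$ at $(uF,F)$ vanishes unless $uH'\subset H$, and the factor coming from $\K$ depends only on $u|_{H'}$. Fix $\varphi=(u-1)|_{H'}\co H'\to H$, and let $S$ be the variety of nilpotent endomorphisms of $V$ that extend $\varphi$. Let $x\co S\to\Aff^1$ record the induced map $H/H'\to V/H$, so that $x=0$ exactly when $uH=H$. Let $j\co\Gm\to\Aff^1$ be the inclusion. We must show that
\[
R\Gamma_c(S,x^*Rj_*\C)=0.
\]

Set $H_0=H$ and $H_{i+1}=\varphi^{-1}(H_i)$. These subspaces decrease in steps of codimension one until they reach the largest $\varphi$-invariant subspace $H_\infty\subset H'$. If $\varphi$ is not nilpotent on $H_\infty$, then $S$ is empty. Otherwise passing to $V/H_\infty$ changes $S$ only by an affine factor, so we may assume that $H_\infty=0$. Then $H$ has a basis $v_1,\dots,v_h$ with $H'=\langle v_1,\dots,v_{h-1}\rangle$ and $\varphi v_i=v_{i+1}$.

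Choose $v\notin H$. An extension of $\varphi$ has the form
\[
v_h\mapsto\sum_ia_iv_i+xv,\qquad v\mapsto\sum_ib_iv_i+zv.
\]
Put $a(\lambda)=\sum a_i\lambda^{i-1}$ and $b(\lambda)=\sum b_i\lambda^{i-1}$. The characteristic polynomial of the extension is
\[
(\lambda^h-a(\lambda))(\lambda-z)-xb(\lambda).
\]
This equals $\lambda^{h+1}$ for some $a$ exactly when $z^{h+1}+xb(z)=0$, and then $a$ is unique. Using $y=-b(z)$ as a coordinate, we find that
\[
S\cong\{xy=z^{h+1}\}\times\Aff^{h-1}.
\]
The map $x\co S\to\Aff^1$ is flat and all of its reduced fibers are $\Aff^h$, so the trace map $Rx_!\C\to\C\tw{-h}$ is an isomorphism. By the projection formula, our complex is a twist of $R\Gamma_c(\Aff^1,Rj_*\C)$. This is dual to a twist of $R\Gamma(\Aff^1,j_!\C)$, which is zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twist}]
Let $\K=\U_p*\Delta_{w_0}^{-1}$. The stalk of $\K*\Delta_{w^{-1}}$ on the identity cell is the stalk of $\K$ on the cell of $w$, twisted by $\tw{-(\text{length of }w)}$. It also equals $t(\Delta_{ww_0}^{-1})$. By Lemma~\ref{lem:unip}, $\K$ vanishes away from the open cell. For $w=w_0$ we get $t(\one)=\C\tw{-\binom p2}$, since the unipotent elements that fix $F$ form an affine space of dimension $\binom p2$. So the stalk of $\K$ on the open cell is $\C$, and $\K\cong\Delta_{w_0}$.
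\end{proof}

\section*{Appendix B: Whitehead Doubles}

\setcounter{theorem}{0}
\renewcommand{\thetheorem}{B.\arabic{theorem}}

Here we prove Theorem~\ref{thm:main2}. Satellites of Lagrangian concordances were introduced in \cite{CNS}, and decomposable versions in \cite{GSY}. We describe the case that we need. In a front, write $\sigma_k$ for a crossing of strands $k$ and $k+1$, and $\mathsf{l}_k$ and $\mathsf{r}_k$ for a left or right cusp there.

For a link $\Lambda$ whose components have $tb=-1$, let $\Lambda^{(2)}$ be the union of $\Lambda$ and an oppositely oriented vertical translate, with two extra crossings inserted between each component and its translate. This full twist makes $\Lambda^{(2)}$ the $0$-framed double.

\begin{lemma}
\label{lem:double}
If $L$ is a decomposable disk filling $\Lambda$, then $\Lambda^{(2)}$ has a decomposable filling that is smoothly a pair of parallel copies of $L$. Its augmentation vanishes on chords between the two components, and restricts to $\epsilon_L$ on the first.
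\end{lemma}

\begin{proof}
We double the steps of $L$ from the top down. An isotopy of $\Lambda$ induces one of $\Lambda^{(2)}$. At a pinch site there are four strands. Slide the full twist onto the lower pair, with one crossing on each side of the site. Between these crossings the middle two strands belong to one copy, and the outer two belong to the other. Pinch the middle pair and then the outer pair. These are two parallel copies of the original saddle.

To the left we now see $\sigma_1\mathsf{r}_2\mathsf{r}_1$. A Reidemeister II move changes this to $\sigma_1^2\sigma_2\mathsf{r}_1\mathsf{r}_1$, which is a full twist followed by the double of a right cusp. The same happens on the right. So we have obtained the twisted double of the pinched link.

Finally, the twisted double of the standard unknot has crossings $\sigma_2\sigma_1^2\sigma_2$. Two Reidemeister II moves turn it into two concentric standard unknots, which we fill with disks. The statement about the augmentation holds because the cobordism maps respect the two copies and are compatible with passing to sublinks.
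\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Let $\operatorname{Wh}(\Lambda)$ be obtained from $\Lambda^{(2)}$ by replacing a short pair of parallel strands with the clasp $\mathsf{l}_2\sigma_1\sigma_3\mathsf{r}_2$. This is a Legendrian representative of the positive untwisted Whitehead double. Pinching the middle two strands between the two crossings of the clasp gives $\mathsf{l}_2\sigma_1\mathsf{r}_2\,\mathsf{l}_2\sigma_3\mathsf{r}_2$, which two Reidemeister I moves return to a pair of parallel strands. With Lemma~\ref{lem:double}, this produces a decomposable disk $\operatorname{Wh}(L)$ filling $\operatorname{Wh}(\Lambda)$ from each decomposable disk $L$ filling $\Lambda$.

Suppose that $\operatorname{Wh}(L)$ and $\operatorname{Wh}(L')$ have homotopic augmentations. By \eqref{eq:pinch}, so do the two fillings of $\Lambda^{(2)}$. Both augmentations vanish on chords between different components, so the homotopy restricts to one between $\epsilon_L$ and $\epsilon_{L'}$. Thus nonhomotopic augmentations remain nonhomotopic after doubling. By Theorem~\ref{thm:invariance}, the doubled disks are not smoothly isotopic rel boundary.

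For topological isotopy we argue as in \cite{GHKP}. The disk $\operatorname{Wh}(L)$ lies in a neighborhood $L\times D^2\cong B^4$, where it is a ribbon disk for the Whitehead double of the unknot. That knot is trivial, so the complement of $\operatorname{Wh}(L)$ in this neighborhood has fundamental group $\Z$. The meridian of $L$ has linking number zero with $\operatorname{Wh}(\Lambda)$ and hence is trivial in this group. Since this meridian normally generates $\pi_1(B^4\setminus L)$, van Kampen's theorem gives $\pi_1(B^4\setminus\operatorname{Wh}(L))=\Z$. By a theorem of Conway and Powell \cite{CP}, any two slice disks for the same knot whose complements have fundamental group $\Z$ are topologically isotopic rel boundary.

It remains to find examples. There is a Legendrian $m(9_{46})$ knot with two decomposable disks whose augmentations are not homotopic \cite{Ek}. A connected sum of $j$ copies of this knot can be pinched to their split union. By \eqref{eq:pinch}, it bounds $2^j$ decomposable disks with pairwise nonhomotopic augmentations.
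\end{proof}

\end{document}
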